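\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\hE}{\widehat{\mathbb{E}}}
\newcommand{\hP}{\widehat{\mathbb{P}}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\theoremstyle{plain}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Def}[The]{Definition}
\theoremstyle{definition}
\newtheorem{Rem}[The]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\sc\Large Hypergraph Unreliability in Polynomial Time\\[2mm]
by a Particle System with Rebirth}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
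\noindent The unreliability of a hypergraph is the probability that it becomes disconnected when its hyperedges fail independently. Cen, Li and Panigrahi approximated it in quasi-polynomial time and asked for a polynomial algorithm. We give a fully polynomial randomized approximation scheme, for hyperedges of any size and arbitrary failure probabilities. With $n$ vertices, $m$ hyperedges and a fixed relative precision, it runs in time $mn^{2+o(1)}$. For the probability of splitting into at least $c$ components the time is $mn^{2c-2+o(1)}$. Up to the factor $n^{o(1)}$, this is what the branching contraction algorithm needs just to find a minimum $c$-cut. The proof adapts the martingale analysis of Fleming-Viot particle systems and rests on a bound for the ``carr\'e du champ'' of the unreliability function.
\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{Context and notation}

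Let $G=(V,E)$ be a hypergraph with $n$ vertices and $m\geq1$ hyperedges. Each hyperedge $e$ fails with probability $p_e\in(0,1)$, independently of the others. Given an integer $c$ with $2\leq c\leq n$, the quantity of interest is
$$U:=\P(\text{the remaining hyperedges leave at least $c$ connected components}).$$
For $c=2$ this is the \emph{unreliability} of $G$, whose exact computation is \#P-hard already for graphs \cite{pb83}. One therefore looks for a fully polynomial randomized approximation scheme (FPRAS): an algorithm that finds $U$ within a factor $1\pm\eps$, with probability at least $3/4$, in time polynomial in the size of $G$ and in $1/\eps$. Direct simulation takes about $1/U$ samples, and $U$ may be exponentially small.\medskip

The problem can be phrased in terms of a killed Markov process, as in \cite{egl91}. Put $w_e:=\ln(1/p_e)$, let each hyperedge ring at rate $w_e$, and merge its vertices when it does. Kill the process as soon as fewer than $c$ vertices are left. Then $U$ is the probability of survival up to time $1$. Fleming-Viot particle systems estimate such probabilities by compensating each killing with a rebirth, and by paying for the rebirths with a multiplicative weight. We follow this principle.

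\paragraph{Main assumptions}

Nothing is assumed about the sizes of the hyperedges or the values of the $p_e$. The integer $c$ is fixed, and implicit constants depend on $c$ only. Running times are counted in the real-number model: an arithmetic operation, a comparison, an exponential, a logarithm or a uniform random number costs one unit.

\paragraph{Result}

We obtain an FPRAS for $U$ with running time
$$O\big(m\,n^{4c-4}\,\eps^{-2}\log^2n\big)\quad\text{for every }\eps,
\qquad\qquad m\,n^{2c-2+o(1)}\quad\text{for fixed }\eps .$$
These bounds do not depend on the $p_e$, and there is no additive error. In the same time one can sample the components of $G$, conditionally on there being at least $c$ of them, up to $\eps$ in total variation.\medskip

For graphs, the first FPRAS is due to Karger \cite{k99}. It was accelerated in a series of works, among them \cite{hs18,k16,k20}, and the case $c=2$ now takes almost linear time \cite{clp25}. Hypergraphs of unbounded rank were first treated by Cen, Li and Panigrahi \cite{clp24}. For $c=2$, a common failure probability and fixed $\eps$, they obtain time $m^{O(\log n)}$, and time $m\,n^{O(\log^2n)}$ if an exponentially small additive error is allowed. They leave the existence of a polynomial scheme as an open problem. We know of no later improvement on their bounds.\medskip

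Our method comes from the work of C\'erou, Delyon, Guyader and Rousset \cite{cdgr} on Fleming-Viot systems. Building on Villemonais \cite{v14}, they test the weighted population against the backward semi-group of the killed process. This produces a martingale, whose quadratic variation they split into a branching term and a carr\'e du champ term. We use the same device, with three differences:
\begin{enumerate}[(i)]
\item They fix the process and let the number of particles grow. Here the process is the input, so all estimates must be non-asymptotic and uniform.
\item They assume that the carr\'e du champ is bounded. We have to prove a bound, and its leading constant must be exactly $1$ (Proposition~\ref{pro:cc}).
\item Our population does not have a constant size. Instead, a potential which controls the cost of the simulation is conserved on average. The weights are exponentials of compensators, as in \cite{dm00}.
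\end{enumerate}
The rebirth rule is a continuous time, weighted variant of the branching contraction of Fox, Panigrahi and Zhang \cite{fpz}. Section~\ref{sec:comp} gives further credits.

\paragraph{Examples}

Two examples with $c=2$ show why hypergraphs resist the methods used for graphs. First, take one hyperedge equal to $V$ with a large weight $w_e$, together with a complete graph of small total weight. All $2^{n-1}-1$ cuts then have nearly minimal weight, so they cannot be enumerated as in \cite{k99}. Second, take all subsets of size $n-1$ as hyperedges. Nothing happens until the first ring, and then only two vertices are left. So one cannot rely on the gradual shrinking that drives recursive contraction in \cite{k16,k20}.

\section{Main result}

\subsection{Notation and assumptions}

A \emph{state} is a pair $x=(\Pi,v)$, where $\Pi$ is a partition of $V$ into $k=k(x)$ blocks and $v\in[0,\infty)^E$. It is \emph{alive} if $k\geq c$. The initial state $x_0$ consists of the partition into singletons and $v=w$. In a given state, $|e|$ is the number of blocks met by $e$, and $x/e$ is obtained by merging these blocks, with $v$ unchanged. Hyperedges with $|e|\leq1$ have no effect, and \emph{all sums over $e$ are restricted to $|e|\geq2$}. We call $e$ \emph{lethal} if $x/e$ is not alive.\medskip

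Starting from $x$, keep each $e$ independently with probability $1-\exp(-v_e)$, and merge the blocks along the kept hyperedges. Let $\Pi^*$ be the resulting partition. A \emph{test function} is a function $\ph$ on partitions which vanishes on those with fewer than $c$ blocks. We set $u_\ph(x):=\E[\ph(\Pi^*)]$, and we write $u$ when $\ph$ is the indicator of having at least $c$ blocks. Thus $U=u(x_0)$.\medskip

A \emph{$c$-cut} of an alive state is a partition of its blocks into $c$ non-empty classes. Its weight is the sum of $v_e$ over the hyperedges that meet at least two classes, and $\lambda(x)$ denotes the minimal weight. Next, define
$$f(k):=\binom{k}{c-1}\binom{k-1}{c-1},\qquad \ell:=3+\ln f(n),\qquad F(k):=f(k)^{1+1/\ell}.$$
The function $f$ is non-decreasing, vanishes for $k<c$, and is at least $1$ for $k\geq c$. Moreover $f(n)\leq n^{2c-2}$, $F(n)\leq 3f(n)$ and $\ln F(n)\leq\ell-2$. For an alive state and $|e|\geq2$, let
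$$q_e:=1-\frac{\binom{k-|e|}{c-1}}{\binom{k}{c-1}},\qquad
\rho_e:=\frac{F(k-|e|+1)}{F(k)},\qquad S(x):=\sum_e v_e\,q_e(1-q_e).$$
A lethal hyperedge has $q_e=1$ and $\rho_e=0$. Finally, we will use the constants
$$\eta:=c^{-2}\ell^{-3},\qquad \Lambda:=2c^2\ell^5,\qquad \mu:=1+2\ln\Lambda .$$

\begin{Def}[Particle system]\label{def:ps}
Each particle carries an alive state $x=(\Pi,v)$, a weight $W$ and a vector of rates $a\in[0,\infty)^E$. Initially there is one particle, in state $x_0$ and with weight $1$. Particles behave independently, as follows.
\begin{itemize}
\item Evolution: $\Pi$ is constant, $\dot v=-a$ and $\dot W=-bW$, where
$$b:=\sum_e a_e(1-\rho_e).$$
\item Branching: each non-lethal $e$ with $|e|\geq2$ rings at rate $a_e$. At a ring, a child is created in state $x/e$, with the current weight of its parent. The parent is removed with probability $\rho_e$, and otherwise carries on unchanged.
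\end{itemize}
The rates are constant during \emph{stages} of unit length. They are computed from the state at the beginning of the stage.
\begin{itemize}
\item Regular stage, used when $S(x)>2\ell^2$: $a=(1-2\ell^2/S(x))\,v$. On completion $S=2\ell^2$, and a purge follows.
\item Purge, used when $S(x)\leq2\ell^2$: $a_e=v_e$ if $|e|\geq 2$ and $q_e\geq1-\eta$, and $a_e=0$ otherwise. On completion, the final stage follows.
\item Final stage: $a=v$. On completion $v=0$, and the particle is frozen with $a=0$.
\end{itemize}
A child born during a regular stage or a purge starts a new regular stage or purge, according to its own value of $S$. A child born during the final stage inherits the rates and the end time of that stage.

In the \emph{full scheme}, the initial particle starts with a regular stage or a purge, according to $S(x_0)$. In the \emph{short scheme}, it starts with the final stage.
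\end{Def}

One may think of a lethal ring as a killing followed by a certain rebirth at the same place. Such rings need not be simulated, and they appear only through $b$. The estimators are
$$Z(\ph):=\sum_{i\text{ frozen}}W^i\ph(\Pi^i)\qquad\text{and}\qquad Z:=\sum_{i\text{ frozen}}W^i .$$

\subsection{Main result}

\begin{The}\label{th:mom}
For both schemes, $\E[Z(\ph)]=u_\ph(x_0)$ for every test function $\ph$, and one run takes expected time $O(m f(n)\ell)$. In addition:
\begin{enumerate}[(a)]
\item the short scheme satisfies $\E[Z^2]\leq3\ell f(n)\,U^2$;
\item the full scheme satisfies, for every $0<\theta\leq1/(2\mu)$,
$$\E\big[Z^{1+\theta}\big]\leq12\,\ell\,\exp\big(5\theta+2\theta^2\mu^2\ell\big)\,U^{1+\theta}.$$
\end{enumerate}
\end{The}

Averaging independent runs gives the announced algorithm.

\begin{The}\label{th:main}
There is a constant $C$, depending only on $c$, such that for every $\eps\in(0,1)$ one can compute $\widehat U$ with $\P(|\widehat U-U|\leq\eps U)\geq3/4$ in time
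\begin{equation}\label{eq:time}
O\Big(m\,f(n)\,\eps^{-2}\min\Big\{f(n)\,\ell^2,\ \exp\Big(C\ln\ell\,\sqrt{\ell\ln(\ell/\eps)}\Big)\Big\}\Big).
\end{equation}
For fixed $\eps$, this is $m\,n^{2c-2+o(1)}$.
\end{The}

\begin{Cor}\label{cor:sample}
In expected time \eqref{eq:time}, one can sample a partition of $V$ whose law is within $\eps$, in total variation, of the law of the connected components conditioned on there being at least $c$ of them.
\end{Cor}

\subsection{Some comments on the running time}

Give the hyperedges positive integer capacities $\kappa_e$ and take $p_e=(4f(n))^{-\kappa_e}$. By Lemma~\ref{lem:cut} below, knowing $U$ within a factor $1\pm\frac12$ determines the capacity of a minimum $c$-cut. For $c\geq3$ and unbounded rank, the best bound we know for that problem is $mn^{2c-2}$ up to logarithms \cite{fpz}. For $c=2$ it is $n\sum_e|e|$ up to logarithms \cite{kw96}, which is of order $mn^2$ when the hyperedges are large. A smaller exponent in Theorem~\ref{th:main} would thus improve on these algorithms. For ordinary graphs and $c=2$, on the other hand, \cite{k20,clp25} are faster than our scheme.\medskip

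Let us also explain the three stages. The relative second moment grows when the carr\'e du champ of $u$, divided by $u^2$, exceeds the rebirth rate $b$. For $a=v$, we will show that the former is at most $\lambda+2\ell$ and that the latter is at least $\lambda+S/\ell$. So there is no growth during a regular stage. When $S$ is small, hyperedges with $q_e$ close to $1$ may still carry a huge weight, and the purge disposes of them at almost no loss. What is left has a minimum cut of polylogarithmic weight. There, a moment of order slightly larger than $1$ loses only a factor $n^{o(1)}$.

\subsection{Comparison with earlier algorithms}\label{sec:comp}

Unbiased estimation of unreliability by repeated contraction goes back to Karger \cite{k16}. The idea of contracting a hyperedge and, with a probability depending on its size, also keeping the uncontracted hypergraph is from \cite{fpz}. A bound of the form $U\leq n^2e^{-\lambda}$ for $c=2$, and a separate treatment of large hyperedges, appear in \cite{clp24}. Splitting methods are analysed on trees in \cite{av94} and are used in practice for network reliability \cite{blrst}. Bounding fractional moments along a size-biased lineage is classical for branching processes \cite{hh09}.\medskip

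Polynomiality alone should also follow by another route, which we have not seen in print. A minimum cut gives $U$ within a factor $f(n)$, the problem is self-reducible by deletion and contraction, and Sinclair and Jerrum \cite{sj89} turn such crude approximations into an FPRAS. That route computes minimum cuts at every step of a Markov chain and leads to a much larger polynomial. We do not use it.

\section{Proof}

The central object is the analogue of the martingale of \cite{v14,cdgr}, namely
$$M_t(\ph):=\sum_iW^i_t\,u_\ph(X^i_t),$$
where the sum is over the particles present at time $t$ and $X^i_t$ are their states. We first reduce the moments of $Z$ to an estimate on a single trajectory. We then prove that estimate by bounding the carr\'e du champ.

\subsection{Background on cuts and contractions}

Conditioning on whether $e$ is kept gives
\begin{equation}\label{eq:back}
\frac{\partial u_\ph}{\partial v_e}(x)=u_\ph(x/e)-u_\ph(x).
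\end{equation}
This is the backward equation of the contraction process. For an alive state we have $u(x)>0$, and we set
$$r_e:=\frac{u(x/e)}{u(x)}\in[0,1].$$
In particular, $u$ is non-increasing in each $v_e$. The next lemma is proved in Section~\ref{sec:elem}.

\begin{Lem}\label{lem:rho}
For an alive state and $|e|\geq2$,
$$\rho_e\leq\frac{f(k-|e|+1)}{f(k)}\leq1-q_e,\qquad
1-\rho_e\geq q_e+\frac{q_e(1-q_e)}{\ell},\qquad \rho_e\leq c^2(1-q_e)^2 .$$
\end{Lem}

\begin{Lem}\label{lem:cut}
Every alive state satisfies
\begin{gather}
\lambda(x)\leq\sum_ev_eq_e,\qquad\qquad \lambda(x)+\frac{S(x)}{\ell}\leq\sum_ev_e(1-\rho_e),\label{eq:slack}\\
e^{-\lambda(x)}\leq u(x)\leq f(k)\,e^{-\lambda(x)}.\label{eq:crude}
\end{gather}
\end{Lem}

\begin{proof}
Choose $c-1$ blocks uniformly at random, make each of them a class, and put the other blocks in a last class. A hyperedge with $|e|\geq2$ is cut with probability $q_e$. This gives the first inequality, and the second follows from Lemma~\ref{lem:rho}.

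With probability $e^{-\lambda(x)}$, no hyperedge of a given minimum cut is kept, whence the lower bound in \eqref{eq:crude}. For the upper bound, let each $e$ ring at rate $v_e$ for one unit of time, and contract it when it rings. The final partition has the law of $\Pi^*$. Every $c$-cut of a coarser partition is a $c$-cut of $\Pi$. So, by Lemma~\ref{lem:rho} and \eqref{eq:slack}, the drift of $f(k)$ along this process is at most
$$-f(k)\sum_ev_eq_e\leq-\lambda(x)f(k).$$
Since $f\geq1$ on alive states, $u(x)\leq\E[f(k(\Pi^*))]\leq f(k(x))e^{-\lambda(x)}$.
\end{proof}

\subsection{Well-posedness and cost}

A particle is removed or frozen within three units of time, and its children have fewer blocks than it has. Hence nothing moves after time $T:=3n$. Since $a\leq w$, the population is dominated by a Yule process. Weights are at most $1$, so all the variables below have finite moments of all orders, and Dynkin's formula applies.

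\begin{Lem}\label{lem:count}
For $c\leq j\leq n$, the expected number of particles ever created with exactly $j$ blocks is at most $F(n)/F(j)$.
\end{Lem}

\begin{proof}
We show by induction on $k$ that a particle with $k$ blocks has on average at most $F(k)/F(j)$ descendants with $j$ blocks, itself included. This is clear for $k\leq j$. For $k>j$, a ring of $e$ creates a child of potential $\rho_eF(k)$. By induction, the expected number in question is at most $F(k)/F(j)$ times $\E\sum_{\text{rings}}\rho_e$. The last expectation is the probability that the particle is removed, so it is at most $1$.
\end{proof}

Section~\ref{sec:impl} shows that a particle with $j$ blocks can be handled in time $O(mj)$. As $f(j)\geq j(j-c+1)$ for $j\geq c$, the expected cost of a run is of order at most
$$\sum_{j=c}^nmj\,\frac{F(n)}{F(j)}\leq3mf(n)\sum_{j=c}^n\frac1{j-c+1}=O(mf(n)\ell).$$

\subsection{Martingale analysis}

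\begin{Lem}\label{lem:mart}
For every test function, $M(\ph)$ is a martingale. In particular, $\E[Z(\ph)]=u_\ph(x_0)$.
\end{Lem}

\begin{proof}
Consider a particle in state $x$ with weight $W$. By \eqref{eq:back} and the definition of $b$, its contribution has time derivative
$$W\sum_ea_e\big(\rho_eu_\ph(x)-u_\ph(x/e)\big).$$
The terms of lethal hyperedges vanish. A ring of a non-lethal $e$ changes $M(\ph)$ by $W(u_\ph(x/e)-\rho_eu_\ph(x))$ on average, so the total drift is zero. At time $T$ all particles have $v=0$, and therefore $M_T(\ph)=Z(\ph)$.
\end{proof}

Next, we introduce the \emph{reference process} $(X_t)_{t\leq T}$. It is a single trajectory which follows the stages of Definition~\ref{def:ps}. Every $e$ with $|e|\geq2$, lethal or not, rings at rate $a_e$. At a ring the trajectory takes the place of the child, and it is killed if $e$ is lethal. We set $W_t:=\exp(-\int_0^tb_s\,ds)$ along this trajectory.

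\begin{Lem}\label{lem:many}
For every $t\leq T$ and every non-negative functional $\Psi$ of the lineage of a particle up to time $t$,
$$\E\Big[\sum_iW^i_t\,\Psi(X^i_{[0,t]})\Big]=\E\big[\Psi(X_{[0,t]})\,\un_{X_t\text{ alive}}\big].$$
\end{Lem}

\begin{proof}
A lineage is described by its contractions $(t_1,e_1),\dots,(t_j,e_j)$, and these determine the rates along it. The intensity of particles present at time $t$ with this lineage is
$$\prod_{l=1}^ja_{e_l}(t_l)\,dt_l\ \exp\Big(-\int_0^t\sum_ea_e\rho_e\,ds\Big).$$
Multiplying by $W_t$ replaces $a_e\rho_e$ with $a_e$ in the exponent. The result is the law of the reference process.
\end{proof}

By \eqref{eq:back}, $u(X_t)$ is a bounded martingale, and $u(X_T)$ is the indicator of survival. Let $\hP$ be the law of $X$ conditioned on survival. It has density $u(X_t)/U$ up to time $t$, so under $\hP$ the hyperedge $e$ is contracted at rate $a_er_e$. Define
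$$R_t:=\frac{W_t\,u(X_t)}{U},\qquad R_*:=\sup_{t\leq T}R_t .$$

\begin{Pro}\label{pro:Lp}
For both schemes and every $\theta\in(0,1]$,
$$\E\big[Z^{1+\theta}\big]\leq3\ell\;\hE\big[R_*^\theta\big]\,U^{1+\theta}.$$
\end{Pro}

\begin{proof}
Put $p=1+\theta$, $y_i=W^i_tu(X^i_t)$, $M_t=\sum_iy_i$, and $D_t=M_t^p-\sum_iy_i^p$, so that $D_0=0$. We bound the part of the drift of $D$ which is due to particle $i$. Write $y=y_i$ and
$$\psi(z):=(z+M_t-y)^p-z^p,\qquad z\geq0 .$$
This function is concave. The deterministic evolution contributes $\psi'(y)\,y\sum_ea_e(\rho_e-r_e)$. A ring of $e$ changes $D$ by $\psi(r_ey)-\psi(y)$ if the parent is removed. Otherwise it changes $D$ by
$$\psi(y+r_ey)-\psi(y)+\big[(y+r_ey)^p-y^p-(r_ey)^p\big].$$
By concavity, the increments of $\psi$ contribute at most $\psi'(y)\,y\sum_ea_e(r_e-\rho_e)$, which cancels the deterministic term. Moreover, $(y+z)^p-y^p-z^p\leq p\,y^\theta z$ for all $y,z\geq0$, as one sees by differentiating in $z$. So the bracket is at most $p\,r_ey^p$, and
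$$\E[Z^p]\leq\E\Big[\sum_iy_i(T)^p\Big]+p\,\E\int_0^T\sum_iy_i(t)^p\sum_ea_e(1-\rho_e)r_e\,dt .$$
Now $y_i^p=W^i_t\,u(X^i_t)\,y_i^\theta$. Lemma~\ref{lem:many} and the definition of $\hP$ turn the previous inequality into
$$\frac{\E[Z^p]}{U^p}\leq\hE[R_T^\theta]+p\,\hE\int_0^TR_t^\theta\sum_ea_er_e(1-\rho_e)\,dt
=\hE\Big[R_T^\theta+p\sum_jR_{t_j-}^\theta(1-\rho_{e_j})\Big],$$
where $(t_j,e_j)$ are the contractions of $X$. On a surviving trajectory,
$$\sum_j(1-\rho_{e_j})\leq\sum_j\ln\frac1{\rho_{e_j}}\leq\ln F(n)\leq\ell .$$
We conclude with $1+p\ell\leq3\ell$.
\end{proof}

\begin{Rem}
The predictable quadratic variation of $M$ has derivative
$$\sum_iy_i^2\Big(\sum_ea_e(1-r_e)^2-b+2\sum_ea_e(1-\rho_e)r_e\Big).$$
The first sum in the parentheses is the carr\'e du champ of $u$ divided by $u^2$, and the last one comes from branching. This is the counterpart of the decomposition in \cite{cdgr}. The concavity of $\psi$ plays for $p<2$ the role that orthogonality between particles plays there.
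\end{Rem}

\subsection{$\mathbb{L}_2$ estimate}

Consider a final stage that starts in a state $x$, and count time from its beginning. Then $X_t=(\Pi_t,(1-t)a)$ for $t\in[0,1]$. As long as $X_t$ is alive, \eqref{eq:slack} gives
\begin{equation}\label{eq:final}
(1-t)\,b_t\geq\lambda(X_t)\geq(1-t)\,\lambda(x),\qquad\text{hence}\qquad W_t\leq W_0\,e^{-\lambda(x)t}.
\end{equation}
For the short scheme, $x=x_0$ and $W_0=1$. Combining \eqref{eq:final} with both sides of \eqref{eq:crude}, we get
$$R_t\leq e^{-\lambda(x_0)t}\cdot f(n)\,e^{-(1-t)\lambda(x_0)}\cdot e^{\lambda(x_0)}=f(n).$$
Proposition~\ref{pro:Lp} with $\theta=1$ now proves Theorem~\ref{th:mom}(a). This is already enough for an FPRAS.

\subsection{Carr\'e du champ}

For $r\in[0,1]$ and $\vartheta\in(0,1]$, set
$$h(r):=1-r+r\ln r,\qquad g_\vartheta(r):=1-r-r\,\frac{1-r^\vartheta}{\vartheta},$$
with $h(0)=1$. Note that $g_1(r)=(1-r)^2$. Between contractions, $\ln R$ has derivative $\sum_ea_e(1-r_e)-b$. Under $\hP$, the process $R$ is multiplied by $r_e$ at rate $a_er_e$. Therefore the drift of $R^\vartheta$ under $\hP$ is
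\begin{equation}\label{eq:drift}
\vartheta\,R^\vartheta\Big(\sum_ea_e\,g_\vartheta(r_e)-b\Big).
\end{equation}
The next result is the key to the exponent $2c-2$. Its first half is a Poisson form of the entropic level-one inequality (compare \cite{imr14}). Its second half uses the structure of cuts.

\begin{Pro}\label{pro:cc}
Every alive state satisfies
$$\sum_ev_e\,h(r_e)\leq\lambda(x)\qquad\text{and}\qquad\sum_ev_e(1-r_e)^2\leq\lambda(x)+2\ln f(k).$$
\end{Pro}

\begin{proof}
Let $J_e$ be independent Poisson variables with means $v_e$, and keep $e$ when $J_e\geq1$. Let $A$ be the event that at least $c$ blocks remain, so that $\P(A)=u(x)$. The identity $\E[J_e\,\chi(J_e)]=v_e\E[\chi(J_e+1)]$ gives $\E[J_e\mid A]=v_er_e$.

Take numbers $s_e\in(0,1]$ and write $sv=(s_ev_e)_e$. A change of measure followed by Jensen's inequality yields
$$u(\Pi,sv)=\E\Big[\un_A\prod_es_e^{J_e}\exp\big((1-s_e)v_e\big)\Big]
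\geq u(x)\exp\Big(\sum_ev_e\big(1-s_e+r_e\ln s_e\big)\Big).$$
Since $u(x)\geq e^{-\lambda(x)}$, it follows that
\begin{equation}\label{eq:tilt}
\sum_ev_e\big(1-s_e+r_e\ln s_e\big)\leq\lambda(x)+\ln u(\Pi,sv).
\end{equation}
Bounding $u$ by $1$ and letting $s_e\to r_e$ gives the first claim.

For the second one, take $s_e=\max(r_e,\frac12)$. By monotonicity and \eqref{eq:crude},
$$u(\Pi,sv)\leq u(\Pi,v/2)\leq f(k)\,e^{-\lambda(x)/2}.$$
So the right-hand side of \eqref{eq:tilt} is at most $\frac12\lambda(x)+\ln f(k)$. It remains to check that $1-s_e+r_e\ln s_e\geq\frac12(1-r_e)^2$. For $r_e\geq\frac12$ the left-hand side is $h(r_e)$, and the bound follows from $h(1)=h'(1)=0$ and $h''\geq1$. For $r_e<\frac12$ it equals $\frac12-r_e\ln2$, and the bound follows from $r_e\leq2(1-\ln2)$.
\end{proof}

We will interpolate between these two inequalities with the following lemma, proved in Section~\ref{sec:elem}.

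\begin{Lem}\label{lem:g}
For $\vartheta\in(0,1]$ we have $0\leq h\leq g_\vartheta\leq g_1\leq1$. If moreover $\beta:=\vartheta\mu\leq1$, then
$$g_\vartheta\leq\big(1-\beta+1/\Lambda\big)\,h+\beta\,g_1 .$$
\end{Lem}

\subsection{$\mathbb{L}_{1+\theta}$ estimate}

Throughout this section, $0<\theta\leq1/(2\mu)$, $\vartheta=2\theta$ and $\beta=\vartheta\mu\leq1$. Recall that a non-negative supermartingale $Y$ with $Y_0=1$ satisfies $\hP(\sup Y>y)\leq1/y$. Hence
\begin{equation}\label{eq:max}
\hE\big[\max(1,\sup Y)^{1/2}\big]\leq2 .
\end{equation}
Let $\tau$ be the time at which the reference process of the full scheme enters its final stage.

\begin{Lem}\label{lem:early}
We have $\hE\big[\sup_{t\leq\tau}R_t^\theta\big]\leq2\exp(4\theta)$. Moreover, $\lambda(X_\tau)\leq\Lambda$ almost surely under $\hP$.
\end{Lem}

\begin{proof}
During a regular stage, the current vector $v$ is a positive multiple of $a$, and $S(X_t)\geq2\ell^2$. Lemma~\ref{lem:g}, Proposition~\ref{pro:cc} and \eqref{eq:slack} give
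$$\sum_ev_e\,g_\vartheta(r_e)\leq\lambda(X_t)+2\ell\leq\lambda(X_t)+\frac{S(X_t)}\ell\leq\sum_ev_e(1-\rho_e).$$
So the drift \eqref{eq:drift} is non-positive.

During a purge, only hyperedges with $q_e\geq1-\eta\geq\frac12$ have a non-zero rate. By Lemma~\ref{lem:rho}, they satisfy $\rho_e\leq2c^2\eta\,q_e(1-q_e)$. Since $g_\vartheta\leq1$, and since $S\leq2\ell^2$ at the start of the purge,
$$\sum_ea_e\,g_\vartheta(r_e)-b\leq\sum_ea_e\rho_e\leq2c^2\eta\cdot2\ell^2=\frac4\ell .$$
A contraction that interrupts a purge has $\rho_e\leq\eta$, so it decreases $\ln F(k)$ by at least $1$. A surviving trajectory therefore has at most $\ell-2$ interrupted purges, and one completed purge. Thus the time $\sigma_t$ spent in purges before $t$ is at most $\ell$.

It follows that
$$Y_t:=\big(R_{t\wedge\tau}\exp(-4\sigma_{t\wedge\tau}/\ell)\big)^\vartheta$$
is a supermartingale with $Y_0=1$, and that $R_t^\theta\leq\exp(4\theta)\,Y_t^{1/2}$ for $t\leq\tau$. The first claim follows from \eqref{eq:max}.

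At the end of the completed purge, every $e$ with $|e|\geq2$ and $v_e>0$ has $1-q_e>\eta$. Hence, by \eqref{eq:slack},
$$\lambda(X_\tau)\leq\sum_ev_eq_e\leq\frac{S(X_\tau)}{\eta}\leq\frac{2\ell^2}{\eta}=\Lambda .\qedhere$$
\end{proof}

\begin{Lem}\label{lem:late}
Start the reference process in its final stage, from an alive state $x$ with $\lambda(x)\leq\Lambda$ and with $W_0=1$. Condition it on survival and put $R'_t:=W_tu(X_t)/u(x)$. Then
$$\hE\Big[\sup_{t\leq1}(R'_t)^\theta\Big]\leq2\exp\big(\theta+2\theta^2\mu^2\ell\big).$$
\end{Lem}

\begin{proof}
At time $t<1$ we have $v=(1-t)a$. Lemma~\ref{lem:g} and Proposition~\ref{pro:cc} give
$$\sum_ev_e\,g_\vartheta(r_e)\leq\Big(1+\frac1\Lambda\Big)\lambda(X_t)+2\beta\ell .$$
Dividing by $1-t$ and using \eqref{eq:final}, we obtain
$$\sum_ea_e\,g_\vartheta(r_e)-b_t\leq\frac{b_t}\Lambda+\frac{2\beta\ell}{1-t}.$$
In view of \eqref{eq:drift},
$$Y_t:=\Big((1-t)^{2\beta\ell}\,W_t^{1/\Lambda}\,R'_t\Big)^\vartheta,\qquad0\leq t\leq1-1/\Lambda,$$
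is a supermartingale with $Y_0=1$.

Since $u\leq1$ and $u(x)\geq\exp(-\lambda(x))$, we have $R'_t\leq W_t\exp(\lambda(x))$. We use this in two ways.
\begin{itemize}
\item If $t\geq1-1/\Lambda$, then \eqref{eq:final} gives $R'_t\leq\exp((1-t)\lambda(x))\leq\exp(1)$.
\item If $t\leq1-1/\Lambda$ and $R'_t\geq1$, then $W_t^{1/\Lambda}\geq\exp(-1)$, and so $R'_t\leq\exp(1)\,\Lambda^{2\beta\ell}\,Y_t^{1/\vartheta}$.
\end{itemize}
In all cases,
$$(R'_t)^\theta\leq\exp(\theta)\,\Lambda^{2\theta\beta\ell}\max(1,\sup Y)^{1/2}.$$
As $2\ln\Lambda\leq\mu$ and $\beta=2\theta\mu$, we have $\Lambda^{2\theta\beta\ell}\leq\exp(2\theta^2\mu^2\ell)$. We conclude with \eqref{eq:max}.
\end{proof}

For the full scheme, $R_{\tau+t}=R_\tau R'_t$, where $R'$ is the process of Lemma~\ref{lem:late} started from $X_\tau$. Since $R'_0=1$, we have $R_*\leq\sup_{t\leq\tau}R_t\cdot\sup_{t\leq1}R'_t$. The Markov property at time $\tau$ and the last two lemmas give
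$$\hE[R_*^\theta]\leq4\exp\big(5\theta+2\theta^2\mu^2\ell\big).$$
With Proposition~\ref{pro:Lp}, this proves (b) and completes the proof of Theorem~\ref{th:mom}.

\subsection{Averaging independent runs}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\overline Z$ be the mean of $N$ independent runs. We choose the scheme and $N$ so that, for some $p\in(1,2]$,
\begin{equation}\label{eq:goal}
\E\big|\overline Z/U-1\big|^p\leq\eps^p/8 .
\end{equation}
For the short scheme, Theorem~\ref{th:mom}(a) gives \eqref{eq:goal} with $p=2$ and $N=\lceil24\,\ell f(n)\eps^{-2}\rceil$. This yields the first term of the minimum in \eqref{eq:time}.

Put $Q:=\ln(384\,\ell/\eps^2)$. If $Q>\ell$, then $f(n)\leq\exp(\sqrt{Q\ell})$, and the short scheme also achieves the second term. Suppose now that $Q\leq\ell$. We use the full scheme with
$$\theta=\frac1{2\mu}\sqrt{Q/\ell}\qquad\text{and}\qquad p=1+\theta .$$
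The inequality of von Bahr and Esseen \cite{vbe65} states that independent centred variables satisfy $\E|\sum\xi_j|^p\leq2\sum\E|\xi_j|^p$ for $1\leq p\leq2$. We also have $\E|Z/U-1|^p\leq\E(Z/U)^p+1\leq2\,\E(Z/U)^p$. So Theorem~\ref{th:mom}(b) gives
$$\E\big|\overline Z/U-1\big|^p\leq48\,\ell\,N^{-\theta}\exp\big(5\theta+2\theta^2\mu^2\ell\big).$$
The right-hand side is at most $\eps^2/8\leq\eps^p/8$ as soon as
$$\ln N\geq5+\frac Q\theta+2\theta\mu^2\ell=5+3\mu\sqrt{Q\ell}.$$
Since $\mu=O(\ln\ell)$ and $Q=O(\ln(\ell/\eps))$, this yields the second term of the minimum.

We run whichever scheme has the smaller bound. By \eqref{eq:goal} and Markov's inequality, $\widehat U=\overline Z$ has the required precision with probability at least $7/8$. Stopping the computation at eight times the bound on its expected duration loses at most another $1/8$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sample}]
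Perform the same $N$ runs without stopping early. Choose one frozen particle with probability proportional to its weight, and return its partition. If there is none, return any partition. Let $\ph$ be the indicator of a set of partitions with at least $c$ blocks, and let $\overline Z(\ph)$ be the mean of the $N$ values of $Z(\ph)$. Given the runs, the output lies in this set with probability $\overline Z(\ph)/\overline Z$ when $\overline Z>0$. In all cases, this conditional probability differs from $\overline Z(\ph)/U$ by at most $|\overline Z/U-1|$. Now $\E[\overline Z(\ph)]/U$ is the target probability, and $\E|\overline Z/U-1|\leq\eps$ by \eqref{eq:goal}.
\end{proof}

\section{Technical results}

\subsection{Elementary inequalities}\label{sec:elem}

\begin{proof}[Proof of Lemma~\ref{lem:rho}]
Write $j=|e|$ and $\rho^0=f(k-j+1)/f(k)$. Then $\rho_e=(\rho^0)^{1+1/\ell}\leq\rho^0$, and
$$\rho^0=(1-q_e)\,\binom{k-j+1}{c-1}\Big/\binom{k-1}{c-1}.$$
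Since $j\geq2$, the last ratio is at most $1$, which proves the first claim. Bernoulli's inequality then gives
$$\rho_e\leq(1-q_e)^{1+1/\ell}\leq(1-q_e)(1-q_e/\ell),$$
which is the second claim. The third is trivial if $q_e=1$. Otherwise $k-j\geq c-1$. For $i\geq c-1$ we have $\binom{i+1}{c-1}\leq c\binom i{c-1}$. Applying this with $i=k-j$ and with $i=k-1$ shows that the ratio above is at most $c^2(1-q_e)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:g}]
All the functions equal $1$ at $r=0$. For $r=e^{-y}$ with $y\geq0$,
$$h(r)=1-(1+y)e^{-y}\geq0,\qquad g_\vartheta(r)-h(r)=e^{-y}\int_0^y\big(1-e^{-\vartheta s}\big)\,ds .$$
The integral is non-negative and non-decreasing in $\vartheta$, which gives the first claim.

Put $L=2\ln\Lambda=\mu-1$. Since $\Lambda\geq100$, we have $L\geq4$ and $L^2e^{-L}\leq1/\Lambda$. Suppose that $y\leq L$. For $s\leq y$, the bound $1-e^{-s}\geq s/(1+s)$ gives
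$$1-e^{-\vartheta s}\leq\vartheta s\leq\vartheta\mu\,(1-e^{-s}).$$
Hence $g_\vartheta-h\leq\beta(g_1-h)$. Suppose instead that $y>L$. Then $h\geq\frac12$ and
$$g_\vartheta-h\leq\tfrac12y^2e^{-y}\leq\tfrac12L^2e^{-L}\leq h/\Lambda .$$
As $g_1\geq h$, the second claim holds in both cases.
\end{proof}

\subsection{Implementation}\label{sec:impl}

The values of $F$ and of the binomial coefficients are tabulated once, in time $O(n)$. A particle with $k$ blocks stores the $m\times k$ incidence matrix between hyperedges and blocks, the sizes $|e|$, and, for each $e$, the list of blocks that $e$ misses. It also stores $v$, $a$, its weight, and the parent and hyperedge from which it was created.\medskip

Suppose that a ring of $e$ creates a child with $j$ blocks. These are the $j-1$ blocks missed by $e$ and one merged block. For each hyperedge $e'$, we copy the $j-1$ entries of the blocks missed by $e$. Then $e'$ meets the merged block exactly when its size in the parent exceeds the number of ones just copied. So the data of the child are built in time $O(mj)$, whatever the size of the parent.\medskip

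Drawing the time and the hyperedge of a ring costs $O(m)$, which we charge to the child it creates. A particle goes through at most three stages, and setting up or closing each one costs $O(m)$. Between these events, $v$ and $W$ are explicit functions of time. Thus each particle with $j$ blocks accounts for $O(mj)$ operations. For Corollary~\ref{cor:sample}, the partition of the selected particle is recovered in time $O(n^2)$ by replaying its at most $n$ contractions.

\begin{thebibliography}{99}

\bibitem{av94} D.~Aldous and U.~Vazirani. ``Go with the winners'' algorithms. In \emph{Proc. 35th FOCS}, 1994.

\bibitem{vbe65} B.~von Bahr and C.-G.~Esseen. Inequalities for the $r$th absolute moment of a sum of random variables, $1\leq r\leq2$. \emph{Ann. Math. Statist.}, 36:299--303, 1965.

\bibitem{blrst} Z.~I.~Botev, P.~L'Ecuyer, G.~Rubino, R.~Simard and B.~Tuffin. Static network reliability estimation via generalized splitting. \emph{INFORMS J. Comput.}, 25, 2013.

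\bibitem{clp24} R.~Cen, J.~Li and D.~Panigrahi. Hypergraph unreliability in quasi-polynomial time. In \emph{Proc. 56th STOC}, 2024.

\bibitem{clp25} R.~Cen, J.~Li and D.~Panigrahi. Network unreliability in almost-linear time. In \emph{Proc. 57th STOC}, 2025.

\bibitem{cdgr} F.~C\'erou, B.~Delyon, A.~Guyader and M.~Rousset. A central limit theorem for Fleming-Viot particle systems with soft killing. arXiv preprint, November 2016.

\bibitem{dm00} P.~Del Moral and L.~Miclo. A Moran particle system approximation of Feynman-Kac formulae. \emph{Stochastic Process. Appl.}, 86:193--216, 2000.

\bibitem{egl91} T.~Elperin, I.~Gertsbakh and M.~Lomonosov. Estimation of network reliability using graph evolution models. \emph{IEEE Trans. Reliab.}, 40, 1991.

\bibitem{fpz} K.~Fox, D.~Panigrahi and F.~Zhang. Minimum cut and minimum $k$-cut in hypergraphs via branching contractions. \emph{ACM Trans. Algorithms}, 19, 2023.

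\bibitem{hh09} R.~Hardy and S.~C.~Harris. A spine approach to branching diffusions with applications to $L^p$-convergence of martingales. In \emph{S\'eminaire de Probabilit\'es XLII}, 2009.

\bibitem{hs18} D.~G.~Harris and A.~Srinivasan. Improved bounds and algorithms for graph cuts and network reliability. \emph{Random Structures Algorithms}, 52, 2018.

\bibitem{imr14} R.~Impagliazzo, C.~Moore and A.~Russell. An entropic proof of Chang's inequality. \emph{SIAM J. Discrete Math.}, 28, 2014.

\bibitem{k99} D.~R.~Karger. A randomized fully polynomial time approximation scheme for the all-terminal network reliability problem. \emph{SIAM J. Comput.}, 29:492--514, 1999.

\bibitem{k16} D.~R.~Karger. A fast and simple unbiased estimator for network (un)reliability. In \emph{Proc. 57th FOCS}, 2016.

\bibitem{k20} D.~R.~Karger. A phase transition and a quadratic time unbiased estimator for network reliability. In \emph{Proc. 52nd STOC}, 2020.

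\bibitem{kw96} R.~Klimmek and F.~Wagner. A simple hypergraph min cut algorithm. Technical report, Freie Universit\"at Berlin, 1996.

\bibitem{pb83} J.~S.~Provan and M.~O.~Ball. The complexity of counting cuts and of computing the probability that a graph is connected. \emph{SIAM J. Comput.}, 12:777--788, 1983.

\bibitem{sj89} A.~Sinclair and M.~Jerrum. Approximate counting, uniform generation and rapidly mixing Markov chains. \emph{Inform. and Comput.}, 82:93--133, 1989.

\bibitem{v14} D.~Villemonais. General approximation method for the distribution of Markov processes conditioned not to be killed. \emph{ESAIM Probab. Stat.}, 18:441--467, 2014.

\end{thebibliography}

\end{document}
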